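# The sixth moment of GL(3) *L*-functions with simple supercuspidal ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lindelöf hypothesis on average for the sixth moment of the $L$-functions of Maass forms on $PGL_3$ having a prescribed simple supercuspidal component at a large prime. We prove the same for the second moment of their convolutions with a fixed form on $PGL_3$. Both estimates give the subconvexity exponent $5/24$ in the level aspect.

## 1. Introduction

**1.1. Moments over short families.** An automorphic $L$-function of conductor $C$ satisfies the convexity bound $L(1/2)\ll C^{1/4+\epsilon}$. A sharp moment estimate improves this bound if the family is short enough. For $GL_2$, Yang [Y1] considered the forms of conductor $p^3$ with a given simple supercuspidal component at $p$. There are about $p^2$ of them, and he showed that their fourth moment is $O(p^{2+\epsilon})$. His proof uses a reciprocity formula which is special to degree two, because mirabolic Eisenstein series of higher degree are not generic (see [Y2]).

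For $GL_3$, subconvexity is known for twists of a fixed form ([Mu], [H-N]) and in the spectral aspect ([B-B], [N1]). For unitary groups there are results with ramification at a varying prime [Hu-N]. Blomer, Buttcane and Maga [B-B-M] proved a sharp sixth moment bound for the forms of prime level $N$, but their family has size $N^2$, which is too large to recover convexity. We know of no sharp moment bound for $GL_3$ in the level aspect which implies subconvexity. We prove one here, namely the degree three analogue of Yang's estimate.

**1.2. Notation.** Let $G=PGL_3$, let $U$ be its upper triangular unipotent subgroup, and let $p$ be a prime, which we may assume large. Write $e_p(x)=e^{2\pi ix/p}$ and $K=G(\mathbb Z_p)$. The symbol $\mathbb E$ denotes an average. Let $I^+$ be the group of integral matrices that are upper triangular unipotent modulo $p$. For $a\in\mathbb F_p^\times$ define characters of $I^+$ by
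$$\chi(k)=e_p(k_{12}+k_{23}),\qquad \chi_a(k)=\chi(k)\,e_p(ak_{31}/p).$$
Exactly three irreducible representations of $G(\mathbb Q_p)$ contain $\chi_a$. They are called simple supercuspidal, and they have conductor $p^4$ and formal degree $\asymp p^5$ (see [A-L], Section 3).

Fix $T\ge1$. Let $\mathcal F=\mathcal F(p,a,T)$ be the set of cuspidal automorphic representations $\pi$ of $G$ over $\mathbb Q$ such that

(i) $\pi_p$ contains $\chi_a$,

(ii) $\pi$ is spherical at every other place, including $\infty$,

(iii) the Langlands parameters of $\pi_\infty$ have absolute value at most $T$.

Implied constants may depend on $T$ and $\epsilon$, but never on $p$ or $a$.

**1.3. The main result.**

**THEOREM 1.1.** *For real $|t|\le T$ we have*
$$\sum_{\pi\in\mathcal F}\left|L\left(\tfrac12+it,\pi\right)\right|^6\ll p^{5+\epsilon}.$$
*In particular, $L(\frac12+it,\pi)\ll p^{5/6+\epsilon}$ for every $\pi\in\mathcal F$.*

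**1.4. Comments on the result.**

**REMARK 1.1.** By the formal degree, $p^5$ is the expected size of $\mathcal F$. Since $C=p^4$, the individual bound is $C^{5/24+\epsilon}$. For comparison, the bound of [H-N] for twists by characters of prime conductor is $C^{13/54+\epsilon}$. We do not treat other central characters or other archimedean types, and we do not make the dependence on $T$ explicit.

**REMARK 1.2.** We apply Bessel's inequality to a product of two automorphic functions, as in Bernstein–Reznikov [B-R] and Michel–Venkatesh [M-V]. One of our factors is a theta series. The spectral expansion of such products on the metaplectic group was studied by Nelson [N2] and Biró [Bi]. The use of a wave packet of minimal Eisenstein series to reach standard $L$-functions is taken from Nelson [N1].

**1.5. The Rankin–Selberg analogue.**

**THEOREM 1.2.** *Let $\sigma$ be generated by a Hecke–Maass cusp form for $SL_3(\mathbb Z)$. For real $|t|\le T$ we have*
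$$\sum_{\pi\in\mathcal F}\left|L\left(\tfrac12+it,\pi\times\sigma\right)\right|^2\ll_\sigma p^{5+\epsilon}.$$

The conductor is now $p^{12}$, so the individual bound is again $C^{5/24+\epsilon}$.

**1.6. Outline of the proof.** We split $\chi_a$ into its two factors. From a function $\Psi$ of level one we construct $\Psi^\sharp$, which transforms by $\overline\chi$, and we construct a theta series $\Theta$ which transforms by the conjugate of the other factor. The moment is then at most $p^{4+\epsilon}\|\Psi^\sharp\Theta\|_2^2$, and we need $\|\Psi^\sharp\Theta\|_2^2\ll p^{1+\epsilon}$.

The geometry of numbers gives an essentially sharp fourth moment for $\Theta$. We have no such bound for $\Psi^\sharp$. However, $\Theta$ is invariant under a one-dimensional torus, so it is enough to bound the average of $|\Psi^\sharp|^2$ over this torus in $L^2$. This is a question about the Steinberg representation of $G(\mathbb F_p)$.

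We turn that question into a large sieve inequality for automorphic forms over $\mathbb F_p(X)$ ramified at three places. The theorems of Lafforgue and Deligne prove this inequality when the coefficients are trace functions. Iterating the operator extends it to arbitrary coefficients.

**1.7. Plan of the paper.** Sections 2 and 3 contain preliminaries. We estimate $\|\Psi^\sharp\Theta\|_2$ in Section 4 and prove the theorems in Section 5. The inequality for the Steinberg representation is stated as Lemma 3.3, and its proof is postponed to Section 6.

## 2. Preliminaries on lattices and automorphic forms

**2.1. Lattices and pencils.** We give $\mathcal X=G(\mathbb Q)\backslash G(\mathbb A)$ its invariant probability measure. For $g\in GL_3(\mathbb A)$ and a $\mathbb Z_p$-lattice $M$ of row vectors put
$$\Lambda(g,M)=|\det g|^{-1/3}\left\{\xi g_\infty:\ \xi\in\mathbb Q^3,\ \xi g_p\in M,\ \xi g_\ell\in\mathbb Z_\ell^3\ (\ell\ne p)\right\}.$$
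This depends only on the image of $g$ in $\mathcal X$, and it is Haar distributed among the lattices of covolume $1/\mathrm{vol}(M)$. If $k\in GL_3(\mathbb Q_p)$ has unit determinant, then $\Lambda(gk,M)=\Lambda(g,Mk^{-1})$. A function *of level one* is a rotation invariant function of $\Lambda(g):=\Lambda(g,\mathbb Z_p^3)$.

For lattices of covolume $c$, the mean number of nonzero vectors of length at most $Y$ is $O(Y^3/c)$, and the mean number of linearly independent pairs of such vectors is $O(Y^6/c^2)$. We call these Siegel's formulas (see [Ro]).

Let $\lambda_i$ denote successive minima. On a Siegel set the Haar measure is $a_1^4a_2^2\,d^\times a_1d^\times a_2$ with $a_i\asymp\lambda_i$, so for covolume one
$$\mathrm{meas}\{\lambda_1\le y_1,\ \lambda_2\le y_2\}\ll y_1^4y_2^2.\tag{2.1}$$

A *pencil* is a pair of lattices $e=(\Gamma_-,\Gamma_+)$, where $\Gamma_+$ has covolume $1/p$ and $\Gamma_+/\Gamma_-\cong\mathbb F_p^2$. We write $\Lambda\in e$ for the $p+1$ intermediate lattices. Let $Hh(\Gamma_+)$ be the average of $h$ over the sublattices of index $p$ in $\Gamma_+$. These sublattices are the lines of a projective plane whose points are the $\Gamma_-$. Since two lines meet in exactly one point, for fixed $\Gamma_+$ we have
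$$\mathbb E_{\Gamma_-}\Big|\sum_{\Lambda\in e}\big(h(\Lambda)-Hh(\Gamma_+)\big)\Big|^2\le p\,H(|h|^2)(\Gamma_+).\tag{2.2}$$
The spectral decomposition and the Jacquet–Shalika bound give (see [C-O-U])
$$\|Hh\|_2\ll p^{-1/2}\|h\|_2\qquad\text{if }\textstyle\int h=0.\tag{2.3}$$

**2.2. The two factors.** Let $\tau=\mathrm{diag}(p,1,p^{-1})\in G(\mathbb Q_p)$. For $\Psi$ of level one define
$$\Psi^\sharp(g)=p^2\int_{U(\mathbb Z_p)}\Psi(gu\tau)\chi(u)\,du,\qquad f(e)=p^{-1/2}\sum_{\Lambda\in e}\big(\Psi(\Lambda)-H\Psi(\Gamma_+)\big).$$
Put $N_-=\mathbb Z_p^2\oplus p\mathbb Z_p$, $N_+=p^{-1}\mathbb Z_p\oplus\mathbb Z_p^2$ and $e(g)=(\Lambda(g,N_-),\Lambda(g,N_+))$. For $k\in K$ the pencil $e(gk)$ depends only on the image of $k$ in $G(\mathbb F_p)/\overline B$, where $\overline B$ is the lower triangular group. Every pencil containing $\Lambda(g)$ occurs once in this way.

**LEMMA 2.1.** *We have*
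$$\Psi^\sharp(g)=p^{3/2}\,\mathbb E_{u\in U(\mathbb F_p)}f(e(gu))\chi(u).$$
*In particular, $\Psi^\sharp(gk)=\overline{\chi(k)}\Psi^\sharp(g)$ for $k\in I^+$.*

*Proof.* The matrices $1+pzE_{13}$ lie in the kernel of $\chi$. They move $\mathbb Z_p^3\tau^{-1}$ through the $p$ lattices strictly between $N_-$ and $N_+$ other than $\mathbb Z_p^3$. The remaining terms of $f(e(gu))$ depend only on $\Lambda(gu)$ and $\Lambda(gu,N_+)$. They are invariant under $u\mapsto u(1+zE_{23})$, so they contribute zero. The lemma is proved.

Now put $M_-=p\mathbb Z_p\oplus\mathbb Z_p^2$ and $M_+=\mathbb Z_p^2\oplus p^{-1}\mathbb Z_p$. The intermediate lattices are $M_\infty=\mathbb Z_p^3$ and
$$M_b=\{x\in M_+:\ x_1\equiv bpx_3\ (\mathrm{mod}\ p)\},\qquad b\in\mathbb F_p.$$
Write $\Lambda_b=\Lambda(g,M_b)$ and $\Lambda_\pm=\Lambda(g,M_\pm)$. For a radial Schwartz function $V$ on $\mathbb R^3$, for $Y>0$ and for $\mathrm{Re}\,s>1$ let
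$$\Theta_{V,Y}(g)=\sum_{b\in\mathbb F_p}e_p(-ab)\sum_{v\in\Lambda_b}V(v/Y),$$
$$E(g,s)=\Gamma_{\mathbb R}(3s)\sum_{b\in\mathbb F_p}e_p(-ab)\sum_{0\ne v\in\Lambda_b}|v|^{-3s},$$
where $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$. The terms with $v=0$ cancel in $\Theta_{V,Y}$.

Thus $E$ is the mirabolic Eisenstein series whose Schwartz function at $p$ is $\Phi_p=\sum_be_p(-ab)1_{M_b}$. This function equals $e_p(-ax_1/(px_3))$ if $x\in M_+$ and $px_3$ is a unit, and it vanishes otherwise. Hence
$$\Phi_p(xk)=e_p(-ak_{31}/p)\,\Phi_p(x)\qquad(k\in I^+).\tag{2.4}$$
The matrices $d_s=\mathrm{diag}(1,s,1)$, $s\in\mathbb Z_p^\times$, preserve $M_\pm$ and every $M_b$, so $\Theta_{V,Y}$ is invariant under them.

**2.3. Rankin–Selberg integrals.** Write $L^*=L_\infty L$. For $\pi\in\mathcal F$ and $\sigma$ as in Theorem 1.2, the functions $L^*(s,\pi)$ and $L^*(s,\pi\times\sigma)$ are entire, and their factors at $p$ are $1$. By the functional equations,
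$$p^{2it}L^*(\tfrac12+it,\pi)\quad\text{and}\quad p^{6it}L^*(\tfrac12+it,\pi\times\sigma)\tag{2.5}$$
are constant multiples of real functions of $t$.

The unramified local parameters have real part at most $2/5$ in absolute value [L-R-S]. Therefore $L^*(s,\pi)\ll1$ for $\frac32\le\mathrm{Re}\,s\le\frac52$, and $|L^*(\frac32,\pi)|\gg1$. Also $L^*(\frac12+it,\pi)\ll p^2$ by convexity, and $L^*(\frac52+it,\pi\times\sigma)\ll1$.

Let $\Pi$ be the matrix with rows $e_2$, $e_3$, $(p/a)e_1$, where $a$ is lifted to a unit. It normalizes $I^+$, and $\Pi^3=p/a$. Let $\psi$ be the unramified character of $\mathbb A/\mathbb Q$ with $\psi_p(x/p)=e_p(x)$. By [A-L], Section 3.3, $\pi_p$ has a Whittaker function $J$ supported on the sets $U\Pi^j\mathbb Z_p^\times I^+$ ($j\in\mathbb Z$), of absolute value one there, with
$$J(uk)=\psi_p\big((u_{12}+u_{23})/p\big)\chi_a(k)\qquad(u\in U(\mathbb Q_p),\ k\in I^+).$$
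Let $\varphi_\pi\in\pi$ have $\psi$-Whittaker function $W_p(g)=J(\tau g)$ at $p$, and the normalized spherical Whittaker function elsewhere. At infinity we use the normalization in which the $GL_3\times GL_3$ integral against the Gaussian is $L_\infty$ (Stade [St]).

For $\mu_1+\mu_2+\mu_3=0$ let $E^*_\mu$ be the minimal parabolic Eisenstein series of level one, multiplied by $\prod_{i<j}\xi(1+\mu_i-\mu_j)$, where $\xi=\Gamma_{\mathbb R}\zeta$. Up to an absolute constant, its Whittaker function is the normalized one (see [Go], Chapter 10).

**LEMMA 2.2.** *(i) Let $\Psi$ be the normalized cusp form in $\sigma$, or let $\Psi=E^*_\mu$. In the second case write $L^*(s,\pi\times\sigma)=\prod_iL^*(s+\mu_i,\pi)$. Then*
$$\int_{\mathcal X}\varphi_\pi\Psi^\sharp E(\cdot,s)=c_p\,p^{6s-7}L^*(s,\pi\times\sigma),$$
*where $|c_p|\asymp1$ and $c_p$ is independent of $\pi$, $s$ and $\mu$.*

*(ii) We have $\|\varphi_\pi\|_2^2\ll p^{-4+\epsilon}$.*

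*Proof.* We unfold as in [J-S]. Only the factor at $p$ needs to be computed. With $\mathrm{vol}\,GL_3(\mathbb Z_p)=\mathrm{vol}\,U(\mathbb Z_p)=1$, each set $U\backslash U\tau^{-1}\Pi^j\mathbb Z_p^\times I^+$ has volume
$$\frac{\mathrm{vol}(\mathbb Z_p^\times I^+)}{\mathrm{vol}(\tau^{-1}U(\mathbb Z_p)\tau)}=\frac1{p^4(p^2-1)(p^3-1)}\asymp p^{-9},$$
and $|\det|=p^{-j}$ on it.

In (i) the local integrand is $W_p(g)W^\sharp(g)\Phi_p(e_3g)|\det g|^s$, where $W^\sharp$ is the $\overline\psi$-Whittaker function of $\Psi^\sharp$. It is right $I^+$-invariant by Lemma 2.1 and (2.4). We have $\Phi_p(e_3\tau^{-1}\Pi^j)=1$ for $j=-6$, and it is zero for all other $j$. Finally $W^\sharp(\tau^{-1})=p^2$, because $\psi_p(\tau^{-1}u\tau)=\chi(u)$. This proves (i).

For (ii) take the residue at $s=1$ of the integral of $|\varphi_\pi|^2$ against the mirabolic series of level one. The vector $e_3\tau^{-1}\Pi^j$ is integral exactly when $j\ge-5$, so the factor at $p$ is $\asymp p^{-9}\sum_{j\ge-5}p^{-j}\asymp p^{-4}$. The factor at infinity is $O(1)$. The residue of $L(s,\pi\times\tilde\pi)$ is $O(p^\epsilon)$ by [Li]. The lemma is proved.

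## 3. Preliminaries on finite groups

**3.1. The projective line.**

**LEMMA 3.1.** *For every function $x$ on $\mathbb P^1(\mathbb F_p)$ we have*
$$\mathbb E_{k\in PGL_2(\mathbb F_p)}\Big|\sum_{b\in\mathbb F_p}e_p(-ab)x(kb)\Big|^4\ll\Big(\sum_b|x(b)|^2\Big)^2.$$

*Proof.* We may assume that $x$ has mean zero, so that it lies in the Steinberg representation, which has dimension $p$. For $c\in\mathbb P^1(\mathbb F_p)$ let $N_c$ be the unipotent group fixing $c$, and let $v_{c,\alpha}$ be unit eigenvectors for its nontrivial characters $\alpha$. The left-hand side is
$$\frac{p^2}{p^2-1}\sum_{c,\alpha}|\langle x,v_{c,\alpha}\rangle|^4\le2\sum_c\|P_c(x\otimes\overline x)\|^2,$$
where $P_c$ is the projection to the $N_c$-invariant vectors.

On an irreducible representation $\rho$ the operator $\sum_cP_c$ is the scalar $(p+1)\dim\rho^{N_c}/\dim\rho$. This is at most $2$ if $\dim\rho>1$. The only one-dimensional constituent of our tensor product is the trivial one. There the scalar is $p+1$, while the component of $x\otimes\overline x$ has squared norm $\|x\|^4/p$. The lemma follows.

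**3.2. The Steinberg representation of $PGL_3$.** Write $\mathsf G=G(\mathbb F_p)$ and $\mathsf U=U(\mathbb F_p)$, and let $\mathsf P\subset\mathsf G$ consist of the matrices with last row $(0,0,*)$. The Steinberg representation $\mathrm{St}$ is the only generic constituent of $\mathbb C[\mathsf G/\overline B]$. For $\alpha,\beta\in\mathbb F_p^\times$ it contains a unit vector $v_{\alpha,\beta}$, unique up to a scalar, on which $\mathsf U$ acts by $e_p(\alpha u_{12}+\beta u_{23})$. Put $v=v_{1,1}$. Then $d_sv$ is a multiple of $v_{s,1/s}$.

**LEMMA 3.2.** *The vectors $kv$, $k\in\mathsf P/\mathsf U$, are orthonormal.*

*Proof.* The group $\mathsf P$ is isomorphic to the mirabolic group, so $\mathrm{Ind}_{\mathsf U}^{\mathsf P}\chi$ is irreducible. Hence the natural map from it onto the span of $\mathsf Pv$ is an isometry.

**LEMMA 3.3.** *For every $x\in\mathrm{St}$ we have*
$$\sum_{s\in\mathbb F_p^\times}\ \sum_{k\in\mathsf G/\mathsf U}|\langle x,kv\rangle|^2\,|\langle x,kd_sv\rangle|^2\ll p^\epsilon\|x\|^4.$$

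This will be proved in Section 6.

## 4. Lemmas preparing the proof of Theorem 1.1

**4.1. The factor $\Psi^\sharp$.** Let $\mathcal A\subset\mathcal X$ be the set where $\Lambda_+\setminus\Lambda_\infty$ contains a vector of length at most $Y$.

**LEMMA 4.1.** *Let $\Psi$ be of level one with $|\Psi|\le1$, and put $Q(g)=\mathbb E_s|\Psi^\sharp(gd_s)|^2$. Then $Q\le p^4$, and*
$$\|Q\|_2\ll p^\epsilon,\qquad\int_{\mathcal A}|\Psi^\sharp|^2\ll pY^3.$$

*Proof.* The bound $Q\le p^4$ is trivial. From the definition of $f$ and from (2.2),
$$|f|^2\ll p,\qquad\mathbb E_{\Gamma_-}|f(\Gamma_-,\Gamma_+)|^2\le1.\tag{4.1}$$
Let $\Omega(\Lambda)$ be the average of $|f|^2$ over the pencils containing $\Lambda$.

Fix $g$, and let $x$ be the Steinberg component of the function $k\mapsto f(e(gk))$ on $\mathsf G/\overline B$, with the counting norm. Then $\|x\|^2\ll p^3\Omega(\Lambda(g))$. Realize $v$ as $p^{-3/2}\sum_u\overline{\chi(u)}\delta_{u\overline B}$. Lemma 2.1 then says that $\Psi^\sharp(gk)=\langle x,kv\rangle$ for $k\in K$. Since $|\mathsf P/\mathsf U|\asymp p^3$ and $|\mathsf G/\mathsf U|\asymp p^5$, Lemmas 3.2 and 3.3 give
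$$\mathbb E_{k\in\mathsf P}|\Psi^\sharp(gk)|^2\ll\Omega(\Lambda(g)),\qquad\mathbb E_{k\in K}Q(gk)^2\ll p^\epsilon\,\Omega(\Lambda(g))^2.\tag{4.2}$$

For $h$ of level one put $h^*(e)=\mathbb E_{\Lambda\in e}h(\Lambda)$. By invariance of the measure,
$$\int\Omega h=\int|f|^2h^*.\tag{4.3}$$
If $\|h\|_2=1$, then (2.2) and (2.3) give $\|h^*-\int h\|_2\ll p^{-1/2}$. By (4.1) the function $|f|^2$ has $L^1$-norm at most $1$ and $L^2$-norm $O(p^{1/2})$. So (4.3) is $O(1)$. Hence $\|\Omega\|_2\ll1$, and (4.2) gives the bound for $\|Q\|_2$.

Next let $\nu(\Lambda)$ be the number of nonzero vectors of length at most $pY$ in $\Lambda$. If $w\in\Lambda_+\setminus\Lambda_\infty$, then $pw\in\Lambda_\infty$ and $\Lambda_+=\Lambda_\infty+\mathbb Zw$. So the proportion of $k\in K$ with $gk\in\mathcal A$ is at most $p^{-2}\nu(\Lambda(g))$. The set $\mathcal A$ is invariant under the preimage of $\mathsf P$ in $K$. Therefore, by (4.2) and (4.3),
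$$\int_{\mathcal A}|\Psi^\sharp|^2\ll p^{-2}\int\Omega\nu\le p^{-2}\int|f|^2\big(p^{-1}\nu(\Gamma_+)+\nu(\Gamma_-)\big).$$
We use the second part of (4.1) for the first term and the first part for the second term. The lattices $\Gamma_+$ and $\Gamma_-$ have covolumes $1/p$ and $p$, so by Siegel's formula the last integral is $O((pY)^3)$. The lemma is proved.

**4.2. The theta series.** We call a radial Schwartz function $V$ *admissible* if its integrals over lines and over planes through the origin vanish. Put
$$\|V\|_*=\sup_v\,(1+|v|)^{20}\big(|V(v)|+|\nabla V(v)|\big).$$
Let $\mathcal B\subset\mathcal X$ be the set where $\lambda_2(\Lambda_+)\le Y$.

**LEMMA 4.2.** *Let $V$ be admissible and supported in the unit ball, with $\|V\|_*\le1$. Then $|\Theta_{V,Y}|\ll1_{\mathcal A}$ outside $\mathcal B$, and for $1\le r<2$ we have*
$$\int_{\mathcal B}|\Theta_{V,Y}|^{2r}\ll_r(pY^3)^2(1+Y)^{6r}.$$

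*Proof.* Let $F(\Lambda)=\sum_{v\in\Lambda}V(v/Y)$ for a lattice of covolume at least one. There are three cases.

If $\lambda_2>Y$, the sum runs over a line, and comparison with the integral gives $F\ll1$.

If $\lambda_2\le Y<\lambda_3$, it runs over a plane lattice having a cell of diameter $O(\lambda_2)$. Comparison with the integral gives $F\ll\frac{Y^2}{\lambda_1\lambda_2}\cdot\frac{\lambda_2}Y$.

If $\lambda_3\le Y$, the sum has $O(Y^3)$ terms.

In every case
$$F(\Lambda)\ll(1+Y)^3+R(\Lambda),\qquad R:=\frac Y{\lambda_1}1_{\lambda_2\le Y}.$$
The function $R$ is either $0$ or at least $1$. By (2.1), for covolume one the set $\{R\ge Z\}$ has measure $O(Y^6Z^{-4})$. Hence $\int R^{2r}\ll_rY^6$.

For $b\in\mathbb P^1(\mathbb F_p)$ put $F_b=F(\Lambda_b)-F(\Lambda_-)$, so that $\Theta_{V,Y}=\sum_{b\ne\infty}e_p(-ab)F_b$. Let $n_b=1$ if $\Lambda_b\setminus\Lambda_-$ contains a vector of length at most $Y$, and $n_b=0$ otherwise. Since $R(\Lambda_-)\le R(\Lambda_b)$, we have
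$$F_b\ll(1+Y)^3n_b+R(\Lambda_b).$$
Vectors of $\Lambda_b\setminus\Lambda_-$ belonging to different $b$ are linearly independent. So outside $\mathcal B$ at most one $F_b$ is nonzero, and it is $O(1)$. If $b\ne\infty$, it vanishes outside $\mathcal A$. This is the first assertion.

The common stabilizer of $M_-$ and $M_+$ preserves $\mathcal B$, and it permutes the $M_b$ through the full group $PGL_2(\mathbb F_p)$. Averaging over it and using Lemma 3.1 and Hölder's inequality, we get
$$\int_{\mathcal B}|\Theta_{V,Y}|^{2r}\ll\int_{\mathcal B}\Big(\sum_b|F_b|^2\Big)^r\ll_r(1+Y)^{6r}\int_{\mathcal B}\Big(\sum_bn_b\Big)^2+p^rY^6.$$
On $\mathcal B$, the quantity $(\sum n_b)^2$ is at most twice the number of linearly independent pairs of vectors of length at most $Y$ in $\Lambda_+$. Siegel's formula for pairs completes the proof.

**4.3. The product.**

**LEMMA 4.3.** *Let $\Psi$ be of level one, let $V$ be admissible and let $0<Y\le1$. Then*
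$$\|\Psi^\sharp\Theta_{V,Y}\|_2\ll p^{1/2+\epsilon}Y^{3/2}\|\Psi\|_\infty\|V\|_*.$$

*Proof.* Assume that both norms on the right are $1$. First let $V$ be supported in the unit ball, and allow any $Y>0$. Both $\Theta_{V,Y}$ and $\mathcal B$ are invariant under the $d_s$, so Lemma 4.2 gives
$$\|\Psi^\sharp\Theta_{V,Y}\|_2^2\ll\int_{\mathcal A}|\Psi^\sharp|^2+\int_{\mathcal B}Q\,|\Theta_{V,Y}|^2\ll_r pY^3+\|Q\|_{r'}(pY^3)^{2/r}(1+Y)^6,$$
where $1/r+1/r'=1$. Take $r$ close to $2$ in terms of $\epsilon$. By Lemma 4.1 and interpolation, $\|Q\|_{r'}\ll p^\epsilon$, and we obtain
$$\|\Psi^\sharp\Theta_{V,Y}\|_2\ll p^{1/2+\epsilon}Y^{3/2}(1+Y)^4.\tag{4.4}$$

In general, cut $V$ off smoothly at $|v|\le2^j$. Restore admissibility by subtracting multiples, of size $O(2^{-18j})$, of two fixed radial functions supported in the unit ball. Taking successive differences, we write $V(v)=\sum_{j\ge0}V_j(v/2^j)$, where $V_j$ is admissible and supported in the unit ball, and $\|V_j\|_*\ll2^{-17j}$. Applying (4.4) with $2^jY$ and summing over $j$, we get the lemma.

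## 5. Proof of the theorems

**5.1. Bessel's inequality.** Write $\mathcal L=\log p$. Let $h$ be entire and rapidly decreasing in vertical strips, with $h(\pm\frac16)=0$. Then
$$\frac1{2\pi i}\int_{(1)}E(g,\tfrac12+u)h(u)Y^{3u}\,du=Y^{-3/2}\Theta_{V,Y}(g),$$
where
$$V(v)=\frac1{2\pi i}\int_{(1)}\Gamma_{\mathbb R}(\tfrac32+3u)h(u)|v|^{-3/2-3u}\,du.$$
Shifting the contour shows that $V$ is a Schwartz function and that $\|V\|_*$ is controlled by $h$ on $|\mathrm{Re}\,u|\le10$. The integrals of $V$ over a line and over a plane are multiples of $h(-\frac16)$ and $h(\frac16)$, so $V$ is admissible.

The forms $\varphi_\pi$ are orthogonal. By Lemmas 2.2 (ii) and 4.3, for $Y\le1$ we have
$$\sum_{\pi\in\mathcal F}\Big|p^4Y^{-3/2}\int_{\mathcal X}\varphi_\pi\Psi^\sharp\Theta_{V,Y}\Big|^2\ll p^{5+\epsilon}\|\Psi\|_\infty^2\|V\|_*^2.\tag{5.1}$$

**5.2. A bounded wave packet.** Define $A$ by $e^A=\mathcal L^{13}$, and put
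$$\omega(z)=1-e^{A(z^2-1)},\qquad\Delta(\mu)=\prod_{i<j}(\mu_i-\mu_j).$$
We take $h(u)=\omega(6u)e^{3u^2}$ and
$$\Psi=\int_{\mathrm{Re}\,\mu=(2,0,-2)}E^*_\mu\,\Delta(\mu)^2\prod_{i<j}\omega(\mu_i-\mu_j)\,e^{\mu_1^2+\mu_2^2+\mu_3^2}\,d\mu.$$
Then $\|V\|_*\ll\mathcal L^{O(1)}$.

The factors $\Delta$ and $\omega$ cancel all poles of $\prod\xi(1+\mu_i-\mu_j)$, so we may shift the contour freely in each term of the Eisenstein series. Thus $\Psi(\Lambda)$ is a sum over the flags of primitive sublattices of $\Lambda$, and a flag with covolumes $c_1,c_2$ contributes
$$\ll\mathcal L^{O(1)}\max(c_1,c_2,1/c_1,1/c_2)^{-20}.$$
If some flag has $c_1,c_2\in[1/Z,Z]$, then $\Lambda$ and its dual have first minimum at least $Z^{-2}$, so there are $O(Z^{18})$ such flags. Hence $\|\Psi\|_\infty\ll\mathcal L^{O(1)}$.

Put $Y=e^x$ and $u_i=u+\mu_i$. By Lemma 2.2 (i), the expression inside the absolute value in (5.1) is, up to a constant of size $\asymp1$,
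$$I_\pi(x)=\frac1{(2\pi i)^3}\int_{(i\mathbb R)^3}\kappa(\mathbf u)\Delta(\mathbf u)^2\prod_{i=1}^3L^*(\tfrac12+u_i,\pi)\,p^{2u_i}e^{u_i^2+xu_i}\,du_i,$$
where $\kappa(\mathbf u)=\omega(2u_1+2u_2+2u_3)\prod_{i<j}\omega(u_i-u_j)$. The factor $\kappa\Delta^2$ is real on the contour, so $|I_\pi(-x)|=|I_\pi(x)|$ by (2.5). Therefore
$$\sum_{\pi\in\mathcal F}|I_\pi(x)|^2\ll p^{5+\epsilon}\qquad\text{for every real }x.\tag{5.2}$$

**5.3. Proof of Theorem 1.1.** It remains to remove the weight $\kappa\Delta^2$.

**LEMMA 5.1.** *Let $y:\mathbb R\to\mathbb C$ be smooth, with $y(x)\ll p^8e^{-|x|}$ and $\|y\|_\infty\ge1/p$. Then there is a point $x_0\ll\mathcal L$ at which*
$$|yy''-y'^2|\gg\mathcal L^{-2}\|y\|_\infty^2.$$

*Proof.* Let $|y(x)|\cosh(x/\mathcal L)$ attain its maximum at $x_0$. The maximum is at least $1/p$, so $x_0\ll\mathcal L$, and hence $|y(x_0)|\gg\|y\|_\infty$. At $x_0$ we have
$$\mathrm{Re}\,(\log y)''\le-\mathcal L^{-2}\cosh^{-2}(x_0/\mathcal L).$$
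Since $yy''-y'^2=y^2(\log y)''$, the lemma follows.

Define
$$S(x)=\frac1{2\pi i}\int_{(0)}L^*(\tfrac12+u,\pi)\,p^{2u}e^{u^2+xu}\,du,\qquad m_\pi=\|S\|_\infty.$$
Shifting to $\mathrm{Re}\,u=2$ and using (2.5), we get $S^{(j)}(x)\ll_jp^4e^{-2|x|}$. By inversion at $u=1$,
$$p^2\ll\Big|\int S(x)e^{-x}dx\Big|\ll\int\min(m_\pi,p^4e^{-2|x|})e^{|x|}dx\ll p^2m_\pi^{1/2},$$
so $m_\pi\gg1$. The part $|u|>\mathcal L$ of the integral defining $S$ is negligible. Bernstein's inequality therefore gives $\|S^{(j)}\|_\infty\ll_j\mathcal L^jm_\pi$.

Let $D_2=SS''-S'^2$ and $D_3=\det(S^{(i+j)})_{0\le i,j\le2}$. Sylvester's determinant identity gives
$$SD_3=D_2D_2''-D_2'^2.$$
We apply Lemma 5.1 first to $S$ and then to $D_2$. We obtain $\|D_2\|_\infty\gg\mathcal L^{-2}m_\pi^2$, and then a point $x_0\ll\mathcal L$ with
$$|D_3(x_0)|\gg\mathcal L^{-6}m_\pi^3.$$

If $\kappa$ were replaced by $1$, then $I_\pi$ would equal $6D_3$, as one sees by expanding the two Vandermonde determinants. On $(i\mathbb R)^3$ the function $\kappa-1$ is a linear combination of Gaussians, and it is the Fourier transform of a measure of total variation $O(e^{-A})$. Since $\Delta^2$ has degree six,
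$$I_\pi=6D_3+O(e^{-A}\mathcal L^6m_\pi^3),\qquad I_\pi'\ll\mathcal L^7m_\pi^3.$$
By the choice of $A$, we get $|I_\pi|\gg\mathcal L^{-6}m_\pi^3$ on an interval of length $\gg\mathcal L^{-13}$ around $x_0$. Integrating (5.2) over $x\ll\mathcal L$ gives
$$\sum_{\pi\in\mathcal F}m_\pi^6\ll p^{5+\epsilon}.\tag{5.3}$$
Finally, for $|t|\le T$ Fourier inversion gives $L(\frac12+it,\pi)\ll\int|S|\ll\mathcal Lm_\pi$. Theorem 1.1 is proved.

**5.4. Proof of Theorem 1.2.** Take for $\Psi$ the cusp form in $\sigma$, and let $h(u)=(1-36u^2)e^{3u^2}$. By (5.1), Lemma 2.2 (i) and (2.5), the estimate (5.2) holds for
$$I_\pi(x)=\frac1{2\pi i}\int_{(0)}L^*(\tfrac12+u,\pi\times\sigma)\,p^{6u}h(u)e^{3xu}\,du.$$
Shifting to $\mathrm{Re}\,u=2$ gives $I_\pi(x)\ll p^{12}e^{-6|x|}$. The function $h$ does not vanish on the imaginary axis, so
$$|L(\tfrac12+it,\pi\times\sigma)|^2\ll1+\mathcal L\int_{|x|\le2\mathcal L}|I_\pi(x)|^2dx.$$
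We have $|\mathcal F|\ll p^{5+\epsilon}$ by (5.3) and $m_\pi\gg1$. The theorem follows.

## 6. On the tensor square of the Steinberg representation

In this section we prove Lemma 3.3. For $s_1,s_2\in\mathbb F_p^\times$ let $B(s_1,s_2)$ be the sum, over $k\in\mathsf G/\mathsf U$, of the orthogonal projections of $\mathrm{St}\otimes\mathrm{St}$ to the vectors $k(v\otimes v_{s_1,s_2})$. It is positive semidefinite and commutes with $\mathsf G$. It does not change if $v\otimes v_{s_1,s_2}$ is replaced by $v_{\alpha,\beta}\otimes v_{s_1\alpha,s_2\beta}$.

The inner sum in Lemma 3.3 is $\langle B(s,1/s)(x\otimes x),x\otimes x\rangle$. By Cauchy–Schwarz, the term $s=-1$ is at most the term $s=1$. So it is enough to prove
$$\|B(1,1)\|\ll1,\qquad\Big\|\sum_{s\ne\pm1}B(s,1/s)\Big\|\ll p^\epsilon.\tag{6.1}$$
It suffices to do this on each multiplicity space
$$\mathcal M=(\mathrm{St}\otimes\mathrm{St}\otimes\rho)^{\mathsf G},$$
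uniformly in the irreducible representation $\rho$ of $\mathsf G$. We now fix $\rho$.

**6.1. Automorphic forms on the projective line.** Let $\Bbbk=\mathbb F_p(X)$, let $\mathbb O\subset\mathbb A_\Bbbk$ be the ring of integral adeles, and put $\mathbf K=G(\mathbb O)$. This group acts on $\mathrm{St}\otimes\mathrm{St}\otimes\rho$ through its reductions at the places $1,-1,\infty$. Let $\mathcal H$ be the space of square integrable functions
$$\varphi:G(\Bbbk)\backslash G(\mathbb A_\Bbbk)\to\mathrm{St}\otimes\mathrm{St}\otimes\rho,\qquad\varphi(gk)=k^{-1}\varphi(g)\quad(k\in\mathbf K).$$
Since $G(\Bbbk)\cap\mathbf K=\mathsf G$, we can identify $\mathcal M$ with the subspace of functions supported on $G(\Bbbk)\mathbf K$. We normalize the measure so that this identification is isometric. The orthogonal projection to $\mathcal M$ is then $\varphi\mapsto\varphi(1)$.

Let $Z=\mathbb F_p\setminus\{\pm1\}$ and $s(z)=(1+z)/(1-z)$. This maps $Z$ bijectively to $\mathbb F_p^\times\setminus\{-1\}$, and $s(-z)=1/s(z)$. For $z\in Z$ put $\varpi=X-z$. Let $T_z$ be $p^{-1}$ times the Hecke operator of $\mathrm{diag}(\varpi,1,1)$ at $z$. Its adjoint belongs to $\mathrm{diag}(\varpi,\varpi,1)$. These are commuting normal operators on $\mathcal H$. We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$ for some prime $\ell\neq p$.

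**LEMMA 6.1.** *Let $\lambda:Z\to\mathbb C$ belong to the joint spectrum of the $T_z$. Then $\lambda$ is the trace function of a lisse Weil sheaf $\mathcal V$ on $\mathbb P^1\setminus\{\pm1,\infty\}$, of rank three and pure of weight zero. Its monodromy at $\pm1$ is unipotent. Its monodromy at $\infty$ is tame, with eigenvalues depending only on $\rho$. In particular, $\|T_z\|\le3$.*

*Proof.* By the spectral decomposition ([M-W1], [M-W2]), $\lambda$ belongs to a representation unitarily induced from a Levi subgroup. Each inducing factor is either cuspidal, or a character of $GL_2$ or $GL_3$. In the second case the vectors fixed by the principal congruence subgroup at the place $1$ would contain no generic representation of $\mathsf G$. But they contain $\mathrm{St}$, so all factors are cuspidal.

Lafforgue's theorem attaches to each factor an irreducible sheaf, pure of weight zero, compatibly with the local correspondence at every place ([La], VI.9, VII.5, VII.6). Let $\mathcal V$ be the sum of these sheaves.

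At the three ramified places the local representation has depth zero. Its inertial class is determined by the cuspidal support of the representation of $\mathsf G$ that it contains [M-P]. For $\mathrm{St}$ this is the class of the unramified principal series. This gives the statements on monodromy.

**LEMMA 6.2.** *For $s_2\ne-1$ we have $\|\sum_{s_1}B(s_1,s_2)\|\ll1$.*

*Proof.* By Lemma 3.2 the vectors $k(v\otimes v_{s_1,s_2})$ with $k\in\mathsf P/\mathsf U$ and $s_1\in\mathbb F_p^\times$ are orthonormal. They are all fixed by the $p^2$ operators $(1+s_2N)\otimes(1-N)$, where $1+N$ runs over the unipotent radical of $\mathsf P$. Hence the sum of the projections to them is at most the average of these operators.

We sum over $\mathsf G/\mathsf P$. Every nilpotent matrix $N$ of rank one occurs for exactly one conjugate of $\mathsf P$, so
$$\sum_{s_1}B(s_1,s_2)\le2+p^{-2}D,\qquad D=\sum_N(1+s_2N)\otimes(1-N),$$
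the last sum being over all nilpotent matrices of rank one.

Write $s_2=s(z)$, and let $T'$ be the Hecke operator of $\mathrm{diag}(\varpi,1,\varpi^{-1})$. We have $T'=p^2T_zT_z^*-(p^2+p+1)$, so $\|T'\|\ll p^2$. It is enough to show that $D$ is the compression of $T'$ to $\mathcal M$.

For $\varphi\in\mathcal M$, the cosets contributing to $(T'\varphi)(1)$ correspond to the elements $\gamma\in G(\Bbbk)$ which are integral away from $z$, lie in the given double coset at $z$, and satisfy $\gamma(\infty)=1$. Divisors of degree zero are principal, so $\gamma$ lifts to a matrix which is regular and invertible away from $z$ and has elementary divisors $\varpi,1,\varpi^{-1}$ at $z$. Such matrices are exactly $1+N/(X-z)$ with $N$ nilpotent of rank one. The contribution of this matrix is
$$\Big(\big(1+\tfrac N{1-z}\big)\otimes\big(1-\tfrac N{1+z}\big)\otimes1\Big)\varphi(1).$$
Replacing $N$ by $(1+z)N$ we obtain $D$. The lemma is proved.

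This gives the first part of (6.1).

**6.2. Whittaker coefficients.** If $\rho$ is not generic, then $B(s_1,s_2)$ vanishes on $\mathcal M$ for $s_1,s_2\ne-1$. So assume that $\rho$ has a unit vector $w$ on which $\mathsf U$ acts by $\chi^{-2}$. For $z_1\ne z_2$ in $Z$ put
$$\delta=\mathrm{diag}\big((X-z_1)(X-z_2),\,X-z_2,\,1\big),\qquad y=v_{1,1}\otimes v_{-1,-1}\otimes w,$$
$$y_{z_1,z_2}=\big(\delta(1)^{-1}\otimes\delta(-1)^{-1}\otimes1\big)y.$$
The three factors of $y_{z_1,z_2}$ transform under $\mathsf U$ by the characters with parameters
$$(1-z_1,1-z_2),\qquad(1+z_1,1+z_2),\qquad(-2,-2).\tag{6.2}$$
Let $\eta_{z_1,z_2}$ be $|\mathsf G/\mathsf U|^{1/2}$ times the projection of $y_{z_1,z_2}$ to $\mathcal M$. By uniqueness of the Whittaker vector in $\rho$,
$$\langle B(s(z_1),s(z_2))\varphi,\varphi\rangle=|\langle\varphi,\eta_{z_1,z_2}\rangle|^2\qquad(\varphi\in\mathcal M).\tag{6.3}$$

**LEMMA 6.3.** *There is a vector $\eta\in\mathcal H$ such that $\eta_{z_1,z_2}=T_{z_1}^*T_{z_2}\eta$ for all $z_1\ne z_2$ in $Z$.*

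*Proof.* Let $\psi_0$ be the character of $\mathbb A_\Bbbk/\Bbbk$ defined by $e_p$ and the residues of the differential $2\,dX/(X^2-1)$. For $\varphi\in\mathcal H$ put
$$W_\varphi(g)=\int_{U(\Bbbk)\backslash U(\mathbb A_\Bbbk)}\varphi(ug)\psi_0(u_{12}+u_{23})\,du.$$
We compute $\langle W_\varphi(\delta),y_{z_1,z_2}\rangle$ in two ways.

First we conjugate $u$ by the rational matrix $\delta$. The differential is then replaced by $2(X-z_i)\,dX/(X^2-1)$ in the $i$-th entry. These differentials have only simple poles, at $1,-1,\infty$, with the residues (6.2). We have $U(\mathbb A_\Bbbk)=U(\Bbbk)U(\mathbb O)$, so the integral can be taken over $U(\mathbb O)$. It equals the projection of $\varphi(1)$ to $y_{z_1,z_2}$. Our inner product is therefore $\langle\varphi(1),y_{z_1,z_2}\rangle$.

Secondly, we factor $\delta$ adelically as $\delta_1\delta_2\delta_\infty k$. Here $\delta_1=\mathrm{diag}(X-z_1,1,1)$ at $z_1$, $\delta_2=\mathrm{diag}(X-z_2,X-z_2,1)$ at $z_2$ and $\delta_\infty=\mathrm{diag}(X^2,X,1)$ at $\infty$. The element $k\in\mathbf K$ has reductions $\delta(1),\delta(-1),1$. So the inner product is $\langle W_\varphi(\delta_1\delta_2\delta_\infty),y\rangle$.

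The character $\psi_0$ is unramified at $z_i$, so $W_\varphi$ vanishes on nondominant diagonal elements there. Only $p^2$ cosets of each Hecke operator survive, and
$$W_{T_{z_1}T_{z_2}^*\varphi}(\delta_\infty)=p^2\,W_\varphi(\delta_1\delta_2\delta_\infty).$$
We take for $\eta$ the vector representing the bounded functional
$$\varphi\mapsto p^{-2}|\mathsf G/\mathsf U|^{1/2}\langle W_\varphi(\delta_\infty),y\rangle.$$
Then $\langle\varphi,\eta_{z_1,z_2}\rangle=\langle T_{z_1}T_{z_2}^*\varphi,\eta\rangle$ for every $\varphi\in\mathcal H$. The lemma is proved.

Let $d\lambda$ be the spectral measure of $\eta$. Let $\mathsf M$ be the Gram matrix of the vectors $\eta_{z,-z}$, $z\in Z\setminus\{0\}$. By (6.3), the second part of (6.1) says that $\|\mathsf M\|\ll p^\epsilon$. By Lemma 6.3,
$$\langle\mathsf Mc,c\rangle=\int\Big|\sum_zc(z)\overline{\lambda(z)}\lambda(-z)\Big|^2d\lambda.\tag{6.4}$$

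**6.3. Monodromy.** Write $\mathcal V'$ for the pullback of $\mathcal V$ by $z\mapsto-z$.

**LEMMA 6.4.** *Let $\mathcal G$ be a geometrically irreducible sheaf on a dense open subset of $\mathbb A^1$. The sheaves $\mathcal V$ of Lemma 6.1 for which $\mathcal G$ is a geometric constituent of $\mathcal V^\vee\otimes\mathcal V'$ form $O(1)$ geometric isomorphism classes, with an absolute constant.*

*Proof.* We work over $\overline{\mathbb F}_p$. The sheaves are semisimple by purity [De]. The tame fundamental group of $\mathbb P^1$ minus three points is topologically generated by three generators of inertia with product one, and that of $\mathbb A^1$ is trivial. Since the monodromy at $\pm1$ is unipotent, the monodromy group of $\mathcal V$ has no nontrivial finite or toric quotient. Hence it is connected and semisimple, and the same holds for a sum of two such sheaves. We distinguish three cases.

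*The group is not $SL_3$.* Then it is trivial, or it is the image of $SL_2$ under one of two homomorphisms. In the latter case the generators at $\pm1$ come from an irreducible pair of unipotent matrices in $SL_2$. Such a pair is determined up to conjugacy by the trace of its product. The eigenvalues at $\infty$ leave $O(1)$ choices for this trace.

*The group is $SL_3$ and $\mathcal V'\cong\mathcal V$.* Then $\mathcal V$ descends along $z\mapsto z^2$ to an irreducible tame sheaf on $\mathbb P^1\setminus\{0,1,\infty\}$. Its monodromy at $1$ is unipotent, and there are $O(1)$ choices for the eigenvalues at $\infty$. Its monodromy at $0$ has square one, and by irreducibility it is not scalar. After a quadratic twist it is a reflection. By Levelt's theorem ([B-H], Section 3), an irreducible triple with product one, of which one member is a reflection, is determined up to conjugacy by the eigenvalues of the other two. So there are $O(1)$ classes.

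*The group is $SL_3$ and $\mathcal V'\not\cong\mathcal V$.* By Goursat's lemma the group of $\mathcal V\oplus\mathcal V'$ is $SL_3\times SL_3$ or the graph of an outer automorphism. So either $\mathcal G=\mathcal V^\vee\otimes\mathcal V'$, or $\mathcal V'\cong\mathcal V^\vee$ and $\mathcal G$ is $\mathrm{Sym}^2\mathcal V^\vee$ or $\mathcal V$. In each case the irreducible sheaf $\mathrm{Ad}\,\mathcal V$ occurs in $\mathcal G\otimes\mathcal G^\vee$, which has rank at most $81$. By Goursat's lemma again, $\mathrm{Ad}\,\mathcal V$ determines $\mathcal V$ up to duality. The lemma is proved.

**6.4. The large sieve for trace functions.** By a *basic function* we mean the trace function of a geometrically irreducible middle extension sheaf on $\mathbb A^1$, pure of weight zero. We use Deligne's theorem [De] in the following form. Let a sheaf of bounded conductor be lisse and pure of weight zero on an open subset of $\mathbb A^1$, and suppose that it has no geometrically trivial constituent. Then the sum of its trace function is $O(\sqrt p)$. It follows that basic functions of bounded conductor from distinct geometric classes, together with delta functions, are orthonormal up to $O(p^{-1/2})$ after normalization (see [F-K-M]).

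**LEMMA 6.5.** *If $c$ is a delta function or a basic function of conductor at most $C$, then $\langle\mathsf Mc,c\rangle\ll_C\|c\|^2$.*

*Proof.* For delta functions this follows from (6.3) and Lemma 6.2. So let $c$ be the trace function of $\mathcal G$. We may assume that $p$ is large in terms of $C$.

Put $n(\lambda)=p^{-1}\sum_{z\in Z}|\lambda(z)|^2$. Geometric constituents of $\mathcal V$ that are not fixed by Frobenius contribute nothing to its trace function. So $\lambda$ is a linear combination of at most three basic functions of bounded conductor, and their span depends only on the geometric class of $\mathcal V$. By almost orthogonality the coefficients are $O(n(\lambda)^{1/2})$. In particular,
$$\sum_{z_1\ne z_2}|\lambda(z_1)\lambda(z_2)|^2\asymp p^2n(\lambda)^2.$$

Consider the Gram matrix of all the vectors $\eta_{z_1,z_2}$. By (6.3) and Lemma 6.2 its diagonal entries are $O(1)$ and its norm is $O(p)$. By Lemma 6.3 it is the integral of the positive rank one matrices attached to the functions $\overline{\lambda(z_1)}\lambda(z_2)$. Taking the trace, we get
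$$\int n(\lambda)^2d\lambda\ll1.\tag{6.5}$$
Now restrict the integral to $\lambda$ in a subspace $\mathcal E$ of dimension at most three. We get a smaller positive semidefinite matrix of rank at most nine, so its trace is $O(p)$. Hence
$$\int_{\lambda\in\mathcal E}n(\lambda)^2d\lambda\ll p^{-1}.\tag{6.6}$$

The inner sum in (6.4) is always $O_C(p\,n(\lambda))$. By Deligne's theorem it is $O_C(\sqrt p\,n(\lambda))$ unless $\mathcal G^\vee$ is a constituent of $\mathcal V^\vee\otimes\mathcal V'$. By Lemma 6.4 the exceptional $\lambda$ lie in $O(1)$ subspaces $\mathcal E$. So (6.5) and (6.6) give
$$\langle\mathsf Mc,c\rangle\ll_Cp+p^2\cdot p^{-1}\ll\|c\|^2.$$
The lemma is proved.

**6.5. Arbitrary coefficients.** We say that a function on $\mathbb F_p^n$ has *complexity at most $C$* if it is a linear combination of at most $C$ trace functions of constructible complexes on $\mathbb A^n$, each of complexity at most $C$ in the sense of Sawin [Sa]. No condition is imposed on the coefficients. We use the following results of [Sa] (Theorem 1.1, and Sections 6 and 7), all of which are uniform in $p$.

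(a) Products, pullbacks by polynomial maps of bounded degree, and summation over some of the variables preserve bounded complexity.

(b) Artin–Schreier and Kummer sheaves have bounded complexity, and the complexity of a complex depends only on its base change to $\overline{\mathbb F}_p$.

(c) The cohomology sheaves of a complex of bounded complexity on $\mathbb A^1$ have bounded conductor.

An irreducible lisse sheaf is a constant twist of one that is pure of weight zero [La]. So by (c), a function of bounded complexity on $\mathbb F_p$ is a linear combination of boundedly many delta functions and basic functions of bounded conductor. Almost orthogonality and Lemma 6.5 now give
$$\langle\mathsf Mc,c\rangle\ll_C\|c\|^2\qquad\text{if $c$ has complexity at most }C.\tag{6.7}$$

**LEMMA 6.6.** *The function $\mathsf M(z,z')$, extended by zero to $\mathbb F_p^2$, has complexity $O(1)$.*

*Proof.* By definition,
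$$\mathsf M(z,z')=|\mathsf U|^{-1}\sum_{g\in\mathsf G}\langle g\,y_{z',-z'},\,y_{z,-z}\rangle,$$
and we may sum over $GL_3(\mathbb F_p)$ instead. The summand is a product of three diagonal matrix coefficients of Whittaker vectors. They are evaluated at translates of $g$ by diagonal matrices which are rational in $z$ and $z'$. Each of them is a sum of character values; for example,
$$\langle gw,w\rangle=\mathbb E_{u\in\mathsf U}\,\chi(u)^2\,\mathrm{tr}\,\rho(gu).$$
By (a) it is enough to show that the irreducible characters of $GL_3(\mathbb F_p)$ have bounded complexity.

Such a character is a linear combination of $O(1)$ Deligne–Lusztig characters. By the character formula of [D-L], each of these has the form
$$g\mapsto q(g)\sum_x\theta(x).$$
Here $\theta$ is a character of the unit group of a cubic étale $\mathbb F_p$-algebra, and $x$ runs over the elements of this algebra having the same characteristic polynomial as $g$. For a given algebra, $q(g)$ depends only on the number of distinct eigenvalues of $g$ and on the degree of its minimal polynomial.

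Over $\overline{\mathbb F}_p$ the sheaf of $\theta$ is a product of three Kummer sheaves of linear forms. The lemma therefore follows from (a) and (b).

*Proof of Lemma 3.3.* Let $c$ have complexity at most $C$. By Lemma 6.6 and (a), $\mathsf Mc$ has complexity $O_C(1)$. Since $\mathsf M$ is positive semidefinite, Cauchy–Schwarz and (6.7) give
$$\|\mathsf Mc\|^2\le\langle\mathsf Mc,c\rangle^{1/2}\langle\mathsf M(\mathsf Mc),\mathsf Mc\rangle^{1/2}\ll_C\|c\|\,\|\mathsf Mc\|.$$
Thus $\|\mathsf Mc\|\ll_C\|c\|$. Starting from a delta function $\delta_z$, we obtain by induction that $\|\mathsf M^j\delta_z\|\ll_j1$ for every $j\ge1$. Hence
$$\|\mathsf M\|^{2j}\le\sum_z\|\mathsf M^j\delta_z\|^2\ll_jp.$$
Taking $j>1/(2\epsilon)$ we get $\|\mathsf M\|\ll p^\epsilon$, uniformly in $\rho$. This proves (6.1) and the lemma, and it completes the proof of both theorems.

## List of notation

| Symbol | Section |
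|---|---|
| $G$, $K$, $I^+$, $\chi$, $\chi_a$, $\mathcal F$ | 1.2 |
| $\mathcal X$, $\Lambda(g,M)$, pencils, $H$ | 2.1 |
| $\Psi^\sharp$, $f$, $\Lambda_b$, $\Lambda_\pm$, $\Theta_{V,Y}$, $d_s$ | 2.2 |
| $L^*$, $\varphi_\pi$, $E^*_\mu$ | 2.3 |
| $\mathsf G$, $\mathsf U$, $\mathsf P$, $v_{\alpha,\beta}$ | 3.2 |
| $\mathcal A$, $Q$, $\mathcal B$, admissible | 4.1, 4.2 |
| $B(s_1,s_2)$, $\mathcal M$, $T_z$, $\eta_{z_1,z_2}$, $\mathsf M$ | 6 |
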